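\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Eliminating higher-multiplicity intersections\\ in the optimal dimension range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $r$-fold Whitney trick removes the common points of $r$ disks of dimension $k$ in the $d$-ball when a configuration space obstruction vanishes. It was known for $rd\ge(r+1)k+3$. For $r\ge3$ we prove it for $rd\ge(r+1)k+2$, with arbitrary polyhedra in place of disks, and show that it fails for disks when $rd=(r+1)k+1$. We also give a finer obstruction, stated in terms of fixed points, which is complete for $(2r-2)d\ge(2r-1)k+3$. This range is sharp too. As an application we solve the $r$-fold van Kampen--Flores problem for every $r$.

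{\bf Theorem.} {\it Let $q$ be the least prime power such that $q\ge r$. Every $k$-dimensional complex has an almost $r$-embedding in $\R^d$ if and only if $qk\le(q-1)(d-1)+r-2$.}
\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper determines the range of dimensions in which the $r$-fold Whitney trick works, and shows how to remove $r$-tuple intersections well beyond that range.

Maps are continuous, manifolds are compact and smooth, and complexes are finite and simplicial. A {\it $k$-complex} has dimension at most $k$. Throughout, $r\ge2$ and $d\ge1$. We write $B$ for the unit ball in $\R^d$, and $\delta_r$ for the diagonal $\{(y,\ldots,y)\}$ of $(\R^d)^r$. For a map $f$ put $f^r(x_1,\ldots,x_r):=(fx_1,\ldots,fx_r)$. A map $f:N\to B$ of a manifold is {\bf proper} if $f^{-1}\partial B=\partial N$.

The {\it deleted product} $K^{\times r}_\Delta$ of a complex $K$ is the cell complex formed by the products of $r$ pairwise disjoint simplices of $K$. The symmetric group $\Sigma_r$ acts on it by permuting the factors. A map $f:K\to\R^d$ is an {\bf almost $r$-embedding} if $f^rK^{\times r}_\Delta\cap\delta_r=\emptyset$.

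\begin{Remark}[motivation and earlier results]
(a) Consider a proper map to $B$ of a disjoint union of manifolds of dimensions $n_1,\ldots,n_r$, and put $n:=n_1+\ldots+n_r$. One wants to remove the common points of the $r$ images without changing the map on the boundary. If $n=(r-1)d$, these points are generically isolated. This case was treated in \cite{MW15} in codimension at least 3 (see also \cite{Me18}), and in \cite{AMSW} in codimension 2.

Intersections of positive dimension were studied by Mabillard and Wagner \cite{MW16} and by Skopenkov \cite{Sk17}. The Metastable Local Disjunction Theorem \cite[Theorem 1.3]{Sk17} gives the criterion of Theorem \ref{t:loc}.a below under three assumptions: $rd\ge n+n_i+3$ for each $i$, the manifolds are stably parallelizable, and they are $(n-(r-1)d+1)$-connected. It is conjectured in \cite[Remark 4.3.d]{Sk17} that the last two assumptions are superfluous, and that the criterion holds for polyhedra.

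(b) The global form of this result says that for $rd\ge(r+1)k+3$ a $k$-complex $K$ almost $r$-embeds in $\R^d$ if and only if there is an equivariant map $K^{\times r}_\Delta\to(\R^d)^r-\delta_r$ \cite{MW16}, \cite[Theorem 1.4]{Sk17}. Applications inherit this dimension restriction, see e.g.\ \cite{AKS,BFS}.

(c) In which $\R^d$ does every $k$-complex almost $r$-embed? If $r$ is a prime power, the $r$-fold van Kampen--Flores theorem \cite{Sa91,Vo96} shows that general position gives the right answer. For other $r$ one can do better \cite{Oz,MW15,AMSW}, and this is the source of the counterexamples to the topological Tverberg conjecture. The best general bound so far is $d=k+\lceil(k+3)/r\rceil$ \cite[Theorem 1.4]{AKS}.
\end{Remark}

\begin{Theorem}[Optimal Local Disjunction]\label{t:loc}
Let $r\ge3$. Consider proper maps $f:N\to B$ of disjoint unions $N=N_1\sqcup\ldots\sqcup N_r$ of manifolds of dimensions $n_1,\ldots,n_r$ such that $f\partial N_1\cap\ldots\cap f\partial N_r=\emptyset$. Put $N^\times:=N_1\times\ldots\times N_r$.

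(a) Assume that $rd\ge n+n_i+2$ for each $i$. Then $f|_{\partial N}$ extends to a proper map $\overline f:N\to B$ with $\overline fN_1\cap\ldots\cap\overline fN_r=\emptyset$ if and only if $f^r:\partial N^\times\to B^r-\delta_r$ extends to $N^\times$.

(b) Assume that $n_1,\ldots,n_r<d$ and $rd\le n+n_i+1$ for some $i$. Then there are $N$ and $f$ for which $f^r$ extends but $\overline f$ does not exist. If $rd=n+n_i+1$ for some $i$, then $N_1,\ldots,N_r$ can be taken to be disks.
\end{Theorem}

For disks of equal dimension and $n=(r-1)d$, the codimension 2 case of (a) and the codimension 1 case of (b) are \cite[Theorems 1.9 and 1.10]{AMSW}.

We treat the local and the global questions together. A {\bf disjunction problem} consists of

$\bullet$ a complex $K$ and a subcomplex $K_0$, possibly empty;

$\bullet$ a $\Sigma_r$-invariant cell subcomplex $E\subset K^{\times r}_\Delta$; we denote by $E_0$ the set of points of $E$ having at least one coordinate in $K_0$;

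$\bullet$ a map $f:K\to B$ which is {\it proper}, i.e.\ $f^{-1}\partial B=K_0$, and satisfies $f^rE_0\cap\delta_r=\emptyset$.

A {\bf solution} is a proper map $\overline f:K\to B$ such that $\overline f=f$ on $K_0$ and $\overline f^rE\cap\delta_r=\emptyset$. If $\dim E<(r-1)d$, then a solution exists by general position.

\begin{Theorem}[Global Disjunction]\label{t:glob}
Let $r\ge3$. A disjunction problem with $rd\ge\dim E+\dim K+2$ has a solution if and only if $f^r|_{E_0}$ extends to a $\Sigma_r$-equivariant map $E\to B^r-\delta_r$.

In particular, for $rd\ge(r+1)k+2$ a $k$-complex $K$ almost $r$-embeds in $\R^d$ if and only if there is a $\Sigma_r$-equivariant map $K^{\times r}_\Delta\to(\R^d)^r-\delta_r$.
\end{Theorem}

Theorem \ref{t:loc}.a is the case when $(K,K_0)=(N,\partial N)$ and $E$ is the orbit of $N^\times$. So that theorem holds for arbitrary polyhedral pairs in place of $(N_i,\partial N_i)$.

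\begin{proof}[Proof of the `only if' part, in all dimensions]
The maps $f_t:=(1-t)f+t\overline f$ are proper and coincide on $K_0$. So $f_t^rE_0\cap\delta_r=\emptyset$. Now apply the equivariant homotopy extension theorem to $\overline f^r|_E$ and the homotopy $f_t^r|_{E_0}$.
\end{proof}

\begin{Theorem}[Optimal van Kampen--Flores Theorem]\label{t:vkf}
Let $q$ be the least prime power such that $q\ge r$. Every $k$-complex almost $r$-embeds in $\R^d$ if and only if
$$qk\le(q-1)(d-1)+r-2.\eqno(*)$$
\end{Theorem}

Thus the least such $d$ is $k+1+\big\lceil\frac{k-r+2}{q-1}\big\rceil$. The new part is `if'. The `only if' part combines known arguments, see Remark \ref{r:meth}.b.

\begin{Corollary}\label{c:tve}
Let $d\ge2$, let $r$ not be a prime power, and let $q$ be as above.

(a) The existence of an equivariant map $K^{\times r}_\Delta\to(\R^d)^r-\delta_r$ implies almost $r$-embeddability in $\R^d$ for all $k$-complexes $K$ if and only if $(*)$ holds.

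(b) The simplex of dimension $r\big\lfloor\frac{(q-1)d+r}q\big\rfloor-2$ almost $r$-embeds in $\R^d$.
\end{Corollary}

\begin{proof}
Part (a) follows because such an equivariant map always exists \cite[Theorem 2.2]{AKS}. For (b) take $k=\lfloor((q-1)(d-2)+r-2)/q\rfloor$. The $k$-skeleton of the $(r(k+2)-2)$-simplex almost $r$-embeds in $\R^{d-1}$ by Theorem \ref{t:vkf}. So the simplex itself almost $r$-embeds in $\R^d$ by the Constraint Lemma \cite[Lemma 2.1]{AKS}.
\end{proof}

If $q=r+1$, e.g.\ for $r=6$, then $(*)$ reads $rd\ge(r+1)k+2$. So the second assertion of Theorem \ref{t:glob} is sharp for such $r$. If $q>r+1$, e.g.\ for $r=14$, then (b) raises the leading term $dr\frac r{r+1}$ in the counterexamples of \cite[Theorem 1.1]{AKS} to $dr\frac{q-1}q$.

All our existence results come from one criterion. A {\bf formal solution} of a disjunction problem is a continuous family of maps $G_x:B\to B$, $x\in K$, such that

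$\bullet$ for $x\in K_0$ the map $G_x$ is constant with value $fx$;

$\bullet$ for $(x_1,\ldots,x_r)\in E$ the maps $G_{x_1},\ldots,G_{x_r}$ have no common fixed point.

A solution gives a formal solution in which every $G_x$ is constant.

\begin{Theorem}[Fixed Point Criterion]\label{t:fix}
(a) If $K$ is a $k$-complex and $(2r-2)d\ge(2r-1)k+3$, then a disjunction problem has a solution if and only if it has a formal solution.

(b) If $(2r-2)d=(2r-1)k+2$ and $k>0$, then some disjunction problem with $\dim K=k$ has a formal solution but no solution.
\end{Theorem}

In terms of the codimension $c=d-k$, the range of \cite{MW16,Sk17} is $k\le rc-3$, and the range of Theorem \ref{t:fix}.a is $k\le(2r-2)c-3$. The existence of a formal solution amounts to the vanishing of a single homotopy class (Lemma \ref{l:obs}).

\begin{Remark}[methods and their sources]\label{r:meth}
(a) The earlier proofs perform surgery on intersections of some of the sheets, which requires manifolds, framings and connectivity. We use no surgery. A formal solution is made constant on one simplex at a time, by duality (\S\ref{s:fix}). For double points, the use of duality together with a stable range argument goes back to \cite{We67}; see also \cite{ST91}. What remains is to study the homotopy type of one function space (\S\ref{s:glob}, \S\ref{s:vkf}).

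(b) In \S\ref{s:vkf} we use Arone's model \cite{Ar99} for the Goodwillie tower of a mapping space. The transfer to Sylow subgroups is \"Ozaydin's idea \cite{Oz}; here it is applied successively to the layers $r,\ldots,q-1$ of a tower. Unavoidable subcomplexes come from the constraint method \cite{Gr10,BFZ}. The `only if' part of Theorem \ref{t:vkf} is obtained by applying that method to a partial coincidence theorem of Cohen--Lusk type \cite{CL76,KV11}. We include a direct proof, based on Volovikov's index argument \cite{Vo00}. The example for Theorem \ref{t:fix}.b is a version of the Borromean rings, cf.\ the Singular Borromean Rings Lemma of \cite{AMSW}.

(c) When $r$ is a prime power, we do not determine whether the second assertion of Theorem \ref{t:glob} is sharp. Nor do we claim that Corollary \ref{c:tve}.b is optimal.
\end{Remark}

\section{Proof of the Fixed Point Criterion}\label{s:fix}

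We prove the following more precise form of Theorem \ref{t:fix}.a.

\begin{Proposition}\label{p:fix}
Assume that for every cell $\sigma_1\times\ldots\times\sigma_r$ of $E$ the number $h=\sum_{i=2}^r(d-\dim\sigma_i)$ satisfies $h\ge3$ and $\dim\sigma_1\le2h-3$. If the disjunction problem has a formal solution, then it has a solution.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{t:fix}.a assuming Proposition \ref{p:fix}]
Put $c=d-k$. Then $h\ge(r-1)c$ and $k\le2(r-1)c-3$. If $(r-1)c\ge3$, the proposition applies. Otherwise $k\le1$ and $(r-1)c=2$. Then $rk<(r-1)d$, and general position suffices.
\end{proof}

The following result is used here and in \S\ref{s:vkf}. For a finite pointed CW complex $P$, let $\D P$ be its Spanier--Whitehead dual, and let $P^{(j)}$ be the quotient of $P^{\wedge j}$ by the fat diagonal.

\begin{Theorem}[Arone {\cite{Ar99}}, see also {\cite[\S1]{AK02}}]\label{t:arone}
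For a pointed CW complex $X$ there is a tower of spectra $\ldots\to T_2(P,X)\to T_1(P,X)\to T_0(P,X)=*$ under $\Sigma^\infty\Map_*(P,X)$, natural in $P$ and $X$. The fibre of $T_j\to T_{j-1}$ is naturally equivalent to $(\D P^{(j)}\wedge X^{\wedge j})_{h\Sigma_j}$. If $X$ is $(\dim P)$-connected, then the connectivity of $\Sigma^\infty\Map_*(P,X)\to T_j(P,X)$ tends to infinity with $j$.
\end{Theorem}

Solutions and formal solutions can be transported by homeomorphisms of the ball. So in this section we take $B=[-1,1]^d$. For a compact set $M\subset B$ let $\cV_M$ be the space of maps $B\to B$ having no fixed points in $M$. The constant maps form a subspace $B-M\subset\cV_M$.

\begin{Lemma}[Duality]\label{l:dual}
Let $M\subset B$ be a compact polyhedron with $\dim(M-\partial B)\le d-h$, where $h\ge3$. Then the pair $(\cV_M,B-M)$ is $(2h-3)$-connected.
\end{Lemma}

\begin{proof}
Let $\mathcal C$ be the convex space of maps $B\to\Int B$. Multiplication by $1-\varepsilon$ pushes compact families into the interior. So we may replace our pair by $(\cV,\Int B-M)$, where $\cV:=\cV_M\cap\mathcal C$. This pair does not change when $M$ is replaced by the closure of $M-\partial B$. Thus we may assume that $\dim M\le d-h$ and $M\ne\emptyset$. Put $M_0:=M\cap\partial B$.

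{\it The homotopy type of $\cV$.} For $y\in B$ let $O_y\subset S^{d-1}$ be the set of directions of the non-zero vectors $y-z$, $z\in\Int B$. This is the whole sphere for $y\in\Int B$, and is a spherically convex set containing $y/|y|$ for $y\in\partial B$. Assign to $\xi\in\cV$ the direction field $u(y)$ of $y-\xi(y)$ on $M$. This is a weak equivalence from $\cV$ to the space of maps $u:M\to S^{d-1}$ with $u(y)\in O_y$. Indeed, the lifts of a compact family of such $u$ form a convex set. This set is non-empty, as one sees by extending $y-\varepsilon u(y)$ from $M$ to $B$.

The possible restrictions $u|_{M_0}$ form a contractible space, and they are null-homotopic because $\dim M_0<d-1$. Hence
$$\cV\simeq\Map_*(M/M_0,S^{d-1}),\qquad\text{where }M/\emptyset:=M_+.$$
This space is $(h-2)$-connected. The $j$-th fibre of its tower in Theorem \ref{t:arone} has no homotopy below degree $j(h-1)$. Comparing with $T_1$ we obtain
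$$\widetilde H_i(\cV)\cong H^{d-1-i}(M,M_0)\quad\text{for }i\le2h-3.\eqno(1)$$

{\it The inclusion of the constants.} The formula $(\xi,y)\mapsto y-\xi(y)$ defines a map of pairs $(\mathcal C,\cV)\times(M,M_0)\to(\R^d,\R^d-0)$. The slant product with the pullback of the generator of $H^d(\R^d,\R^d-0)$ gives a homomorphism
$$\widetilde H_i(\cV)=H_{i+1}(\mathcal C,\cV)\to H^{d-1-i}(M,M_0).$$
Its composition with $\iota:\widetilde H_i(\Int B-M)\to\widetilde H_i(\cV)$ is the Alexander--Lefschetz duality isomorphism. So $\iota$ is split injective. By (1), for $i\le2h-3$ its domain and range are isomorphic finitely generated groups. Hence $\iota$ is an isomorphism for these $i$. Both spaces are simply connected because $h\ge3$. The relative Hurewicz theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fix}]
{\it Preliminaries.} We regard a family $G_x$ also as a map $G:K\times B\to B$. By compactness, the absence of common fixed points is preserved by small perturbations of $G$. Let $I=[0,1]$. For a subcomplex $L\subset K$, restrict the standard retraction $K\times I\to K\times0\cup L\times I$ to $K\times1$. We obtain a map
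$$\lambda_L:K\to K\times0\cup L\times I$$
such that $\lambda_L(x)=(x,1)$ for $x\in L$, and $\lambda_L\tau\subset\tau\times I$ for each simplex $\tau$.

It suffices to find any extension $g:K\to B$ of $f|_{K_0}$ with $g^rE\cap\delta_r=\emptyset$. Indeed, then $(1-\varepsilon)g+\varepsilon f$ is a solution for small $\varepsilon>0$.

We may also assume that $f|_{K_0}$ is piecewise linear (PL). To see this, take a small homotopy $f_t:K_0\to\partial B$ from a PL map $f_0$ to $f_1=f|_{K_0}$. A small change of $G$ gives a formal solution with boundary values $f_0$. Suppose that $g$ is an extension of $f_0$ as above. Take the map equal to $g/2$ on $K\times0$ and to $\frac{1+t}2f_t$ on $K_0\times t$. Its composition with $\lambda_{K_0}$ is the required extension of $f_1$.

We now add the simplices outside $K_0$ in order of increasing dimension. Assume that $G$ is a formal solution and $G_x$ is constant for each $x$ in a subcomplex $L\supset K_0$. Take a simplex $\sigma\not\subset L$ with $\partial\sigma\subset L$. It suffices to construct a formal solution $G'$ such that $G'_x$ is constant for each $x\in L\cup\sigma$.

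\smallskip
{\it General position.} Consider all cells $\sigma\times\sigma_2\times\ldots\times\sigma_r$ of $E$, and let $h$ be the minimum of $\sum_{i\ge2}(d-\dim\sigma_i)$ over them. Let $M$ be the set of common fixed points of $G_{x_2},\ldots,G_{x_r}$, united over all these cells and all $x_i\in\sigma_i$. (If there are no such cells, then $M=\emptyset$ and we take $h$ large.) We perturb $G$ so that $M$ becomes a polyhedron with $\dim(M-\partial B)\le d-h$.

First make $G$ PL, keeping it unchanged over $K_0$ and keeping $G_x$ constant for $x\in L$. Let $\mathcal P$ be the vector space of maps $v:K\to\R^d$ which vanish on $K_0$ and are linear on the simplices of the barycentric subdivision. Let $\pi:\R^d\to B$ be the nearest point retraction; it is PL. For small $v\in\mathcal P$ the family $y\mapsto\pi(G_x(y)+v(x))$ is a PL formal solution consisting of constant maps over $L$. Its fixed points in $\Int B$ are given by the equation $G_x(y)+v(x)=y$, which forces $x\notin K_0$.

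For $x_i\in\sigma_i-K_0$ the linear map $v\mapsto(v(x_2),\ldots,v(x_r))$ is onto $\R^{d(r-1)}$, since the $\sigma_i$ are pairwise disjoint. Hence the semialgebraic set
$$\{(v,x_2,\ldots,x_r,y)\ :\ x_i\in\sigma_i,\ y\in\Int B,\ G_{x_i}(y)+v(x_i)=y\text{ for }i=2,\ldots,r\}$$
has dimension at most $\dim\mathcal P+d-h$. So its fibre over a generic $v$ has dimension at most $d-h$. A small generic $v$ gives the required perturbation, which we again denote by $G$.

\smallskip
{\it Modification over $\sigma$.} Since $G$ is a formal solution, $x\mapsto G_x$ is a map of pairs $(\sigma,\partial\sigma)\to(\cV_M,B-M)$. We have $\dim\sigma\le2h-3$. So by Lemma \ref{l:dual} this map is homotopic in $\cV_M$, relative to $\partial\sigma$, to a map into $B-M$. This homotopy, the stationary homotopy over $L$, and $G$ together form a family of self-maps of $B$ parametrized by $K\times0\cup(L\cup\sigma)\times I$. Let $G'$ be its composition with $\lambda_{L\cup\sigma}$. Then $G'=G$ over $L$, and $G'_x$ is constant for $x\in L\cup\sigma$.

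\smallskip
{\it Checking that $G'$ is a formal solution.} Let $x$ lie in a simplex $\tau$. By construction, either $G'_x=G_{x'}$ for some $x'\in\tau$, or $\tau\supset\sigma$ and $G'_x\in\cV_M$. Take a point $(x_1,\ldots,x_r)$ in a cell $\tau_1\times\ldots\times\tau_r$ of $E$. If the first alternative holds for every $x_i$, then there is no common fixed point because $G$ is a formal solution. Otherwise the second alternative holds for, say, $x_1$. Then $\tau_2,\ldots,\tau_r$ do not contain $\sigma$, and $\sigma\times\tau_2\times\ldots\times\tau_r\subset E$. So every common fixed point of $G'_{x_2},\ldots,G'_{x_r}$ lies in $M$, and hence is not fixed by $G'_{x_1}$.
\end{proof}

\section{Proof of the Global Disjunction Theorem}\label{s:glob}

From now on $B$ is the round ball. Given a disjunction problem, let $\cA$ be the affine space of maps $\varphi:K\to\R^d$ equal to $f$ on $K_0$. Put
$$Y:=\{\varphi\in\cA\ :\ 0\notin\varphi^rE\}.$$
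Thus members of $Y$ are required to have no forbidden $r$-tuple point at the origin only.

For $y\in\Int B$ let $\theta_y$ be the homeomorphism of $\R^d$ which is the identity outside $\Int B$, and maps each segment $[y,z]$, $z\in\partial B$, linearly onto $[0,z]$. Take $\rho<1$ so close to 1 that $(y,\ldots,y)\notin f^rE$ for $|y|\ge\rho$. Define
$$\omega:\rho S^{d-1}\to Y\quad\text{by}\quad\omega(y):=\theta_y\circ f.$$
Increasing $\rho$ does not change the homotopy class of $\omega$.

\begin{Lemma}\label{l:obs}
A formal solution exists if and only if $\omega$ is null-homotopic.
\end{Lemma}

\begin{proof}
Let $\varphi_y\in Y$, $|y|\le\rho$, be an extension of $\omega$. Let $\pi:\R^d\to B$ be the radial retraction. Put $G_x(y):=\pi\theta_y^{-1}\varphi_y(x)$ for $|y|\le\rho$, and $G_x(y):=fx$ for $|y|\ge\rho$. For $|y|\le\rho$ the equation $G_x(y)=y$ is equivalent to $\varphi_y(x)=0$. So $G$ is a formal solution.

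Conversely, let $G$ be a formal solution, and put $G^t_x(y):=(1-t)G_x(y)+tfx$. Then $G^\varepsilon$ is a formal solution for some $\varepsilon>0$. For $t\ge\varepsilon$ and $|y|=1$ the equation $G^t_x(y)=y$ implies $x\in K_0$ and $fx=y$. So for $\rho$ close to 1 the maps $x\mapsto\theta_yG^t_x(y)$ belong to $Y$ when $|y|=\rho$ and $\varepsilon\le t\le1$. They also belong to $Y$ when $|y|\le\rho$ and $t=\varepsilon$. This gives a null-homotopy of $\omega$.
\end{proof}

Let $\cA'$ be the affine space of equivariant maps $\Psi=(\Psi_1,\ldots,\Psi_r):E\to(\R^d)^r$ such that $\Psi_i(x_1,\ldots,x_r)=fx_i$ whenever $x_i\in K_0$. Let $Y'\subset\cA'$ consist of the nowhere zero maps. Put
$$c:=d-\dim K\qquad\text{and}\qquad\gamma:=rd-\dim E\ge rc.$$

\begin{Lemma}[Comparison]\label{l:comp}
If $c\ge2$, then $Y$ and $Y'$ are $(\gamma-2)$-connected, and the map $Y\to Y'$, $\varphi\mapsto\varphi^r$, is $(\gamma+c-2)$-connected.
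\end{Lemma}

\begin{proof}[Proof of the `if' part of Theorem \ref{t:glob} assuming Lemma \ref{l:comp}]
The dimension hypothesis says that $\gamma+c\ge d+2$. If $c\le1$, then $\dim E<(r-1)d$, and general position suffices. So let $c\ge2$.

Let $\Phi:E\to B^r-\delta_r$ be the given extension, and put $\Phi_t:=(1-t)\Phi+tf^r$. For some $\varepsilon>0$ the image of $\Phi_\varepsilon$ misses $\delta_r$. For $t\ge\varepsilon$ the map $\Phi_t$ takes $E-E_0$ to $(\Int B)^r$ and equals $f^r$ on $E_0$. So for $\rho$ close to 1 its image contains no point $(y,\ldots,y)$ with $|y|=\rho$. Hence $\theta_y^r\circ\Phi_t\in Y'$ when $|y|=\rho$, $\varepsilon\le t\le1$, and also when $|y|\le\rho$, $t=\varepsilon$. Thus the image of $\omega$ in $Y'$ is null-homotopic.

Since $d-1<\gamma+c-2$, Lemma \ref{l:comp} shows that $\omega$ is null-homotopic in $Y$. By Lemma \ref{l:obs} there is a formal solution.

It remains to check the hypothesis of Proposition \ref{p:fix}. Take a cell of $E$ and put $s:=\dim\sigma_1$. Since $r\ge3$, we have $h\ge2c\ge4$. Also $h+d-s\ge\gamma\ge d+2-c$, so $h\ge s+2-c$. Adding the two bounds gives $2h\ge s+2+c>s+3$.
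\end{proof}

\begin{proof}[Proof of Lemma \ref{l:comp}]
For an invariant subcomplex $F$ with $E_0\subset F\subset E$, put
$$Y_F:=\{\varphi\in\cA:0\notin\varphi^rF\}\qquad\text{and}\qquad Y'_F:=\{\Psi\in\cA':0\notin\Psi F\}.$$
These sets are open in the uniform topology. We have $Y_{E_0}=\cA$ and $Y'_{E_0}=\cA'$.

\smallskip
{\it General position.} Let $A_1,\ldots,A_l\subset K-K_0$ be pairwise disjoint compact polyhedra. Take a family in $\cA$ parametrized by a compact polyhedron $T$ with $\dim T<\sum(d-\dim A_i)$. Then

\smallskip
(2) \ after an arbitrarily small perturbation, no member of the family has a zero in each $A_i$.

\smallskip
\noindent Indeed, make the family PL on each $T\times A_i$. The image of $T\times A_1\times\ldots\times A_l$ in $\R^{dl}$ is then nowhere dense. So it suffices to add a generic small constant near each $A_i$. The property obtained persists under further small perturbations, so (2) can be applied repeatedly.

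The zeros of a compact family in $\cA$ stay away from $K_0$. So applying (2) to each cell of $F$ shows that $Y_F$ is $(\gamma-2)$-connected. The same argument applies to $Y'_F$. Here the perturbations can be made equivariantly, since the $\Sigma_r$-translates of a closed cell are pairwise disjoint.

\smallskip
{\it Adding one orbit of cells.} Let $F^+$ be obtained from $F$ by adding the orbit of a cell $\sigma^\times=\sigma_1\times\ldots\times\sigma_r$ whose boundary lies in $F$. Put $c_i:=d-\dim\sigma_i\ge c$ and $C:=c_1+\ldots+c_r\ge\gamma$. We claim that
$$H_j(Y_F,Y_{F^+})\to H_j(Y'_F,Y'_{F^+})\ \text{ is bijective for }j\le C+c-2\text{ and onto for }j=C+c-1.\eqno(3)$$
Assume (3). Induction and the five lemma show that $H_j(Y)\to H_j(Y')$ is bijective for $j<\gamma+c-2$ and onto for $j=\gamma+c-2$. Since both spaces are simply connected, the lemma follows.

To prove (3) we compute both sides. We use the following consequence of the Freudenthal theorem. For $b\ge2$ the reduced homology of $\Omega^mS^{m+b-1}$ is $\Z$ in degree $b-1$ and is zero in the other degrees up to $2b-3$.

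\smallskip
{\it The right-hand side of (3).} Restriction from $F^+$ to $F$ shows that the homotopy fibre of $Y'_{F^+}\to Y'_F$ is $\Omega^{rd-C}S^{rd-1}$. The base is $(\gamma-2)$-connected, and $C\ge\gamma\ge c+2$. By the relative Serre spectral sequence, $H_j(Y'_F,Y'_{F^+})$ is $\Z$ for $j=C$ and is zero for the other $j\le C+c-1$. The isomorphism with $\Z$ takes a relative cycle $z$ to the degree of the evaluation map from $z\times(\sigma^\times,\partial\sigma^\times)$ to $(\R^{rd},\R^{rd}-0)$.

\smallskip
{\it The left-hand side of (3).} Let $V\subset\cA$ be the open set of maps with no zeros on $\partial\sigma_1\cup\ldots\cup\partial\sigma_r$. Let $Z\subset V$ consist of the maps having a zero in each $\sigma_i$, and put $Z_1:=V-Y_F$. Both sets are closed in $V$. Since $\partial\sigma^\times\subset F$, we have $Y_F-Y_{F^+}=Z-Z_1$. So by excision
$$H_j(Y_F,Y_{F^+})\cong H_j(V-Z_1,V-Z_1-Z)\cong H_j(V-(Z\cap Z_1),V-Z).$$

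Every cell of $F$ has a factor $\tau$ containing none of the $\sigma_i$. Otherwise, the factors being disjoint, a permutation of $\sigma^\times$ would be a face of that cell. Such a $\tau$ is disjoint from the interiors of $\sigma_1,\ldots,\sigma_r$. A map in $Z\cap Z_1$ has a zero in each of these $r$ interiors, and one more zero in $\tau-K_0$ for some such $\tau$. For a compact family in $V$, and for all nearby families, these zeros stay in compact subpolyhedra of the $r+1$ disjoint sets. So by (2) the pair $(V,V-(Z\cap Z_1))$ is $(C+c-1)$-connected. Hence
$$H_j(Y_F,Y_{F^+})\cong H_j(V,V-Z)\quad\text{for }j\le C+c-2.$$

Let $V_i$ be the space of maps $\sigma_i\to\R^d$ which equal $f$ on $\sigma_i\cap K_0$ and have no zeros on $\partial\sigma_i$. Let $V_i^0\subset V_i$ consist of the maps with no zeros at all. Restriction gives a homotopy equivalence of pairs $(V,V-Z)\simeq\prod_i(V_i,V_i^0)$. The space $V_i$ is $(c_i-1)$-connected, and the homotopy fibre of $V_i^0\to V_i$ is $\Omega^{d-c_i}S^{d-1}$. So $H_j(V_i,V_i^0)$ is $\Z$ for $j=c_i$ and is zero for the other $j\le2c_i-2$. Again the isomorphism with $\Z$ is the degree of evaluation.

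By the K\"unneth formula, $H_j(V,V-Z)$ is $\Z$ for $j=C$ and is zero for the other $j\le C+c-2$. The product of the generators has degree $\pm1$ under evaluation on $\sigma^\times$. All the inclusions used above preserve this degree. So the map in (3) takes a generator to a generator for $j=C$, and (3) follows.
\end{proof}

\section{Proof of the Optimal van Kampen--Flores Theorem}\label{s:vkf}

Let $K$ be a $k$-complex. Consider the disjunction problem with $K_0=\emptyset$, $E=K^{\times r}_\Delta$ and $f\equiv0$. Its solutions are almost $r$-embeddings. The map $\omega$ parametrizes a sphere of non-zero constant maps, centred at the origin.

A subcomplex $L\subset K$ is {\bf unavoidable} if it contains at least one of any $r$ pairwise disjoint simplices of $K$. Let $\cL$ be the poset of unavoidable subcomplexes. Its order complex $|\cL|$ is contractible, since $K$ is the greatest element. For a pointed CW complex $X$ define spectra
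$$\Theta(X):=\hocolim_{L\in\cL^{op}}\Sigma^\infty\Map_*(L_+,X)\qquad\text{and}\qquad\Theta_j(X):=\hocolim_{L\in\cL^{op}}T_j(L_+,X).$$
Constant maps $K\to X$ give a natural transformation $\Sigma^\infty X\to\Theta(X)$. For $X=S^m$ it defines a class $o_m\in\pi_m\Theta(S^m)$.

\begin{Lemma}\label{l:model}
There is an equivalence $\Sigma^\infty Y\simeq\Theta(S^{d-1})$ taking the stable class of $\omega$ to $\pm o_{d-1}$.
\end{Lemma}

\begin{proof}
A map $\varphi$ belongs to $Y$ if and only if the simplices on which it has no zero form an unavoidable subcomplex. So the open sets $U_L:=\{\varphi:0\notin\varphi L\}$, $L\in\cL$, cover $Y$. We have $U_L\cap U_{L'}=U_{L\cup L'}$, and $\cL$ is closed under unions. Hence $\hocolim U_L\to Y$ is a weak equivalence. Restriction and normalization give equivalences $U_L\to\Map(L,S^{d-1})$, natural in $L$. The pointed homotopy colimit of these mapping spaces is obtained from the unpointed one by collapsing the contractible complex $|\cL|$. Finally, $\omega$ is a sphere of constant maps in $U_K$.
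\end{proof}

Homotopy colimits of spectra preserve fibre sequences and homotopy orbits. So by Theorem \ref{t:arone} the fibre of $\Theta_j(X)\to\Theta_{j-1}(X)$ is
$$\Lambda_j(X)=(W_j\wedge X^{\wedge j})_{h\Sigma_j},\qquad\text{where}\quad W_j:=\hocolim_{L\in\cL^{op}}\D\big((L_+)^{(j)}\big).$$

\begin{Lemma}\label{l:layers}
The spectrum $W_j$ is contractible for $j<r$. For every $j\ge1$ it has no homotopy below degree $r-1-jk$.
\end{Lemma}

\begin{proof}
The statement does not involve the group action. Filter $K^j$ by adding one product cell at a time. This induces a filtration of $(L_+)^{(j)}$, natural in $L$. Take a cell $\sigma_1\times\ldots\times\sigma_j$ and put $S:=\{\sigma_1,\ldots,\sigma_j\}$. If $L$ contains all members of $S$, then the corresponding filtration quotient is a complex $Q$ of dimension at most $jk$, independent of $L$. Otherwise this quotient is a point. So $W_j$ is built by finitely many cofibre sequences from the spectra
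$$\D Q\wedge\big(|\cL|/|\cL_S|\big),\qquad\text{where}\quad\cL_S:=\{L\in\cL:\sigma\not\subset L\text{ for some }\sigma\in S\}.$$

Cover $|\cL_S|$ by the order complexes of the posets $\{L\in\cL:\sigma\not\subset L\}$, $\sigma\in S$. For non-empty $S'\subset S$ let $K_{S'}$ be the largest subcomplex of $K$ containing no member of $S'$. The intersection of the posets indexed by $S'$ has the greatest element $K_{S'}$ if $K_{S'}$ is unavoidable, and is empty otherwise. So $|\cL_S|$ is homotopy equivalent to the nerve of this cover.

If $|S'|<r$, then $K_{S'}$ is unavoidable, because pairwise disjoint simplices cannot contain the same member of $S'$. So the nerve contains the $(r-2)$-skeleton of the simplex on $S$. Hence it is $(r-3)$-connected, and is the whole simplex if $j<r$. Since $|\cL|/|\cL_S|$ is equivalent to the suspension of the nerve, the lemma follows.
\end{proof}

A reduced homotopy functor $\Xi$ from pointed spaces to spectra has a canonical map $\Sigma\Xi(X)\to\Xi(\Sigma X)$. It gives homomorphisms
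$$s:\pi_m\Xi(S^m)\to\pi_{m+1}\Xi(S^{m+1})$$
which commute with natural transformations. In particular, $s(o_m)=o_{m+1}$.

\begin{Lemma}\label{l:susp}
If $j\ge2$ is not a prime power, then $s=0$ for $\Xi=\Lambda_j$.
\end{Lemma}

\begin{proof}
The map $\Sigma\Lambda_j(X)\to\Lambda_j(\Sigma X)$ is obtained from the diagonal $\Delta:S^1\to(S^1)^{\wedge j}$ by smashing with $W_j\wedge X^{\wedge j}$ and taking homotopy orbits. The map $\Delta$ is the one-point compactification of the inclusion of the diagonal line in $\R^j$.

Take a prime $p$ and a Sylow $p$-subgroup $\Gamma\subset\Sigma_j$. Since $j$ is not a power of $p$, the group $\Gamma$ is not transitive. So it fixes a vector of $\R^j$ outside the diagonal. Translating the diagonal to infinity along this vector is a $\Gamma$-equivariant null-homotopy of $\Delta$. Hence $s$ vanishes on the image of
$$\pi_m(W_j\wedge(S^m)^{\wedge j})_{h\Gamma}\to\pi_m\Lambda_j(S^m).$$
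This map is onto after localization at $p$. Indeed, the transfer followed by the projection is a self-map of the bounded below spectrum $\Lambda_j(S^m)$. On homology it is multiplication by the index of $\Gamma$, so it is a $p$-local equivalence. Thus $s$ vanishes after localization at every prime, and hence $s=0$.
\end{proof}

\begin{proof}[Proof of the `if' part of Theorem \ref{t:vkf}]
Put $c:=d-k$. Then $(*)$ reads
$$k\le(q-1)(c-1)+r-2.\eqno(4)$$
If $k<(r-1)c$, then general position suffices. So let $k\ge(r-1)c$. Together with (4) this gives $(q-r)(c-1)\ge1$. Hence $q>r\ge6$, $c\ge2$ and $d\ge rc\ge2r$. There is a power of 2 between $r$ and $2r-2$, so $q\le2r-2$. Therefore
$$d-1\ge q-r+1\qquad\text{and}\qquad k\le(2r-3)c-r+1.\eqno(5)$$

{\it The layers below $q$.} We show by induction that for $1\le m\le q-r+1$ the image of $o_m$ in $\pi_m\Theta_{r+m-2}(S^m)$ is zero. For $m=1$ this holds because $\Theta_{r-1}$ is contractible by Lemma \ref{l:layers}. Assume it holds for some $m\le q-r$, and put $j:=r+m-1$. Then the image of $o_m$ in $\pi_m\Theta_j(S^m)$ comes from $\pi_m\Lambda_j(S^m)$. Since $r\le j<q$, the number $j$ is not a prime power. So by Lemma \ref{l:susp} the image of $o_{m+1}=s(o_m)$ in $\pi_{m+1}\Theta_j(S^{m+1})$ is zero. This completes the induction.

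Applying $s$ further and using (5), we see that $o_{d-1}$ maps to zero in $\pi_{d-1}\Theta_{q-1}(S^{d-1})$.

\smallskip
{\it The layers from $q$ on.} By Lemma \ref{l:layers}, $\Lambda_j(S^{d-1})$ has no homotopy below degree $r-1+j(c-1)$. For $j\ge q$ this number is at least $k+c=d$, by (4). Since $k\le d-2$, the connectivity of $\Theta(S^{d-1})\to\Theta_j(S^{d-1})$ tends to infinity by Theorem \ref{t:arone}. So $\pi_{d-1}\Theta(S^{d-1})\to\pi_{d-1}\Theta_{q-1}(S^{d-1})$ is injective. Hence $o_{d-1}=0$.

\smallskip
{\it Completion.} By Lemma \ref{l:model}, $\omega$ is stably null-homotopic. By Lemma \ref{l:comp}, $Y$ is $(rc-2)$-connected. By (5), $d-1\le(2r-2)c-r\le2(rc-2)$. So $\omega$ is null-homotopic by the Freudenthal theorem, and Lemma \ref{l:obs} gives a formal solution. By (5) again, $k\le(2r-2)c-3$. So Theorem \ref{t:fix}.a gives an almost $r$-embedding.
\end{proof}

\begin{proof}[Proof of the `only if' part of Theorem \ref{t:vkf}]
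Assume that $(*)$ fails. Let $\Delta$ be the simplex with $q(k+2)-1$ vertices, and let $K$ be its $k$-skeleton. Suppose that $K$ almost $r$-embeds in $\R^d$. Extend the almost $r$-embedding to a map $(f_1,\ldots,f_d):\Delta\to\R^d$.

The $q$-fold deleted product $X$ of $\Delta$ is $(\dim\Delta-q)$-connected \cite{BSS}. Since $(*)$ fails, $\dim\Delta-q\ge m:=(q-1)d+r-2$. Write $q=p^a$, and let $\Gamma=(\Z/p)^a$ permute the $q$ coordinates by its regular action.

Put $g:=(f_1,\ldots,f_{d-1},\dist(\cdot,K))$. For $x=(x_1,\ldots,x_q)\in X$ let $w(x)$ be the projection of $g^q(x)$ to the orthogonal complement of $\delta_q$, and put
$$\mu_i(x):=\max\big\{0,\ \varepsilon-|w(x)|+f_d(x_i)-\max_lf_d(x_l)\big\}.$$
Among $q$ pairwise disjoint faces of $\Delta$, one lies in $K$. So if $w(x)=0$, then all $x_i$ lie in $K$, and their images have the same first $d-1$ coordinates. In that case the maximum of $f_d(x_l)$ is attained at most $r-1$ times. By compactness, for small $\varepsilon>0$ at most $r-1$ of the numbers $\mu_i(x)$ are non-zero, for every $x\in X$. Also $w(x)$ and $\mu(x)$ never vanish together. Normalizing $(w,\mu)$ we obtain a $\Gamma$-map
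$$X\to J:=S^{(q-1)d-1}*\big(\text{the $(r-2)$-skeleton of the simplex with $q$ vertices}\big).$$
The complex $J$ is connected and has dimension $m$. It has no $\Gamma$-fixed points, because $r-1<q$.

Consider the mod $p$ cohomology spectral sequences of the Borel fibrations of $J$ and $X$. By the localization theorem \cite{Hs75}, $H^*(B\Gamma)\to H^*_\Gamma(J)$ is not injective. Since $\dim J=m$, some non-zero element of the bottom row $H^*(B\Gamma)$ vanishes on page $m+2$ for $J$. By naturality it vanishes on page $m+2$ for $X$. But $X$ is $m$-connected, so its bottom row is unchanged up to and including that page. This is a contradiction.
\end{proof}

\section{Examples showing sharpness}

For a proper map $g:D\to B$ of an oriented disk of codimension $c$, let $U(g)\in H^c(B,B-gD)$ be the class dual to the image of the fundamental class. Its restriction to $(\partial B,\partial B-g\partial D)$ depends only on $g|_{\partial D}$.

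\begin{proof}[Proof of Theorem \ref{t:loc}.b]
We may assume that $i=1$. Put $c_j:=d-n_j\ge1$. Assume first that $rd=n+n_1+1$, i.e.\ $d=2c_1+c_2+\ldots+c_r-1$.

\smallskip
{\it Construction.} Put $a:=c_1-1$. Write points of $\R^d$ as $(x,y,t,z_2,\ldots,z_r)$, where
$$x,y\in\R^{a+1},\quad t\in\R,\quad z_2\in\R^{c_2-1},\quad z_3\in\R^{c_3-1},\quad z_j\in\R^{c_j}\text{ for }j\ge4.$$
Define proper disks in $B$ by
$$A_1=\{x=0\},\quad A_2=\{y=0\},\quad N_2=\{t=|x|^2-|y|^2,\ z_2=0\},\quad N_3=\{t=0,\ z_3=0\},$$
and $N_j=\{z_j=0\}$ for $j\ge4$. The spheres $\partial N_2,\ldots,\partial N_r$ meet transversely in
$$T=\{|x|=|y|=1/\sqrt2\}\cong S^a\times S^a,$$
which misses $A_1\cup A_2$.

Form the wedge $A_1\vee A_2$ at the common boundary point $e$ given by $t=1$. Let $N_1$ be an $n_1$-disk, and let $g:N_1\to A_1\vee A_2$ collapse an equatorial disk. Define $f$ on $N_1$ by composing $g$ with the inclusions and pushing $\Int N_1$ slightly into $\Int B$. On $N_2,\ldots,N_r$ let $f$ be the inclusion.

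\smallskip
{\it The map $f^r$ extends.} The only common point of $A_1,N_2,\ldots,N_r$ is the origin. It disappears if $N_2$ is pushed near the origin in the direction of decreasing $t$. For $A_2$ in place of $A_1$, push in the opposite direction. So both these disjunction problems have solutions. By the `only if' part of Theorem \ref{t:glob}, the corresponding maps to $B^r-\delta_r$ extend over $A_l\times N_2\times\ldots\times N_r$ for $l=1,2$. The extensions agree on $e\times N_2\times\ldots\times N_r$, which lies in both boundaries. Composing with $g$ gives a map $N^\times\to B^r-\delta_r$ which is close to $f^r$ on $\partial N^\times$. So $f^r$ extends by the homotopy extension theorem.

\smallskip
{\it There is no $\overline f$.} Let $D$ be one of $A_1,A_2,N_1$, and suppose that the problem for $D,N_2,\ldots,N_r$ has a solution $\overline f$. We may assume that $\overline f$ is radial on a collar of the boundary, and that its restrictions to $N_2,\ldots,N_r$ are smooth and mutually transverse. Then
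$$M:=\{(x_2,\ldots,x_r)\in N_2\times\ldots\times N_r:\overline fx_2=\ldots=\overline fx_r\}$$
is a $(2a+1)$-manifold with boundary $T$. Its defining equations in a product of disks give it a stable framing. The induced framing of $T$ does not depend on $D$ and $\overline f$, up to homotopy.

The manifold $M$ maps to $B-\overline fD$. Take a class in $H^a(B-\overline fD)$ whose coboundary is $U(\overline f|_D)$; for $a=0$ normalize it to vanish at a base point of $T$. Its restriction $u_D\in H^a(T)$ records linking numbers with the image of $\partial D$, and extends over $M$. With suitable orientations, $u_{A_1}=u_1$, $u_{A_2}=u_2$ and $u_{N_1}=u_1+u_2$, where $u_1,u_2$ come from generators of the reduced cohomology of the two factors of $T$. We have $\langle u_1u_2,[T]\rangle=\pm1$.

For even $a$ put $\kappa(u):=\langle u^2,[T]\rangle\in\Z$. For odd $a$ let $\kappa(u)\in\pi^s_{2a}(K(\Z/2,a))\cong\Z/2$ be the reduced framed bordism class of $(T,u\bmod2)$. This is the Kervaire form of $T$; it satisfies $\kappa(u+v)=\kappa(u)+\kappa(v)+\langle uv,[T]\rangle$ modulo 2 \cite{Br72}. In both cases $\kappa$ vanishes on every class that extends over a framed null-bordism of $T$, and
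$$\kappa(u_1+u_2)-\kappa(u_1)-\kappa(u_2)\ne0.$$
The solutions for $A_1$ and $A_2$ show that $\kappa(u_1)=\kappa(u_2)=0$. So $\kappa(u_1+u_2)\ne0$, and there is no solution for $N_1$.

\smallskip
{\it The general case.} Let $b:=n+n_1+1-rd>0$. Then $n_r-b=2c_1+c_2+\ldots+c_{r-1}-1>0$. Take the above example for the dimensions $n_1,\ldots,n_{r-1},n_r-b$. Replace $N_r$ by $N_r\times S^b$, mapped through the projection to $N_r$. The extension of $f^r$ pulls back to the new example. A solution of the new problem would restrict to a solution of the old one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fix}.b]
{\it Construction.} Put $c:=d-k$ and $h:=(r-1)c$. Then $k=2h-2$, $h\ge2$ and $d>h$. Let $K$ be the disjoint union of $k$-disks $P,Q_1,\ldots,Q_{r-1},R_1,\ldots,R_{r-1}$, and let $K_0=\partial K$. Let $E$ be the union of the products of $r$ distinct disks.

Take $r-1$ coordinate $k$-disks in $B$ meeting transversely in a $(d-h)$-disk. Diffeomorphisms of $B$ move two copies of this configuration into disjoint neighbourhoods of two boundary points. This defines $f$ on the $Q_i$ and the $R_i$. Put $M_Q:=\bigcap fQ_i$, $M_R:=\bigcap fR_i$ and $M:=M_Q\sqcup M_R$. Small meridians of $\partial M_Q$ and $\partial M_R$, joined by a path, give a map $S^{h-1}\vee S^{h-1}\to\partial B-M$. Let $f|_{\partial P}$ be its composition with the attaching map of the top cell of $S^{h-1}\times S^{h-1}$. Extend $f$ properly over $P$.

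\smallskip
{\it There is a formal solution.} Since $M_Q$ and $M_R$ are disjoint, restriction to these sets shows that $\cV_M\to\cV_{M_Q}\times\cV_{M_R}$ is a weak equivalence. The map $f|_{\partial P}$ is null-homotopic in $B-M_Q$ and in $B-M_R$, because in each of them one meridian is null-homotopic. So it extends to a map $P\to\cV_M$. Together with the constant maps given by $f$ on the other disks, this is a formal solution.

\smallskip
{\it There is no solution.} Suppose that $\overline f$ is a solution, and redefine $M_Q,M_R,M$ using $\overline f$. Then $\overline fP$ misses $M$, $\overline fQ_1$ misses $M_R$, and $\overline fR_1$ misses $M_Q$. Put $U_Q:=\prod_iU(\overline f|_{Q_i})\in H^h(B,B-M_Q)$. Let $\alpha_Q\in H^{h-1}(B-M_Q)$ be the class with coboundary $U_Q$. Define $U_R$ and $\alpha_R$ likewise.

The meridians and $\overline f|_P$ form a map $S^{h-1}\times S^{h-1}\to B-M$. Under this map $\alpha_Q$ and $\alpha_R$ pull back to the two standard generators, up to sign. So $\alpha_Q\alpha_R\ne0$. On the other hand, the coboundary isomorphism
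$$H^{2h-2}(B-M)\cong H^{2h-1}(B-M_R,B-M)\oplus H^{2h-1}(B-M_Q,B-M)$$
takes $\alpha_Q\alpha_R$ to $(U_Q\alpha_R,\pm\alpha_QU_R)$. The class $\alpha_R$ pulls back to zero on the disk $Q_1$. So $U(\overline f|_{Q_1})\alpha_R=0$ in $H^*(B-M_R,B-M_R-\overline fQ_1)$ by the projection formula, and hence $U_Q\alpha_R=0$. Similarly $\alpha_QU_R=0$. Thus $\alpha_Q\alpha_R=0$, a contradiction.
\end{proof}

\end{document}
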